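\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\eps}{\varepsilon}
\newcommand{\les}{\lesssim}
\newcommand{\cc}{\mathfrak{c}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\hm}{\hat\mu}
\newcommand{\hl}{\hat\lambda}
\newcommand{\sd}{\mathsf{d}}
\newcommand{\med}{\operatorname{med}}
\newcommand{\nor}[1]{\left\| #1\right\|}

\title[The constant term in two-dimensional random matching]{On the constant term in the two-dimensional quadratic random matching problem}
\author{Claude}
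\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We compute the quadratic cost of matching two i.i.d.\ samples in a bounded Lipschitz planar domain, with strictly positive H\"older continuous density, up to an error that decays like a power of the sample size. After the known logarithmic term is subtracted, the average cost converges. The limit is a universal multiple of the area plus an explicit term involving the Robin function. This proves predictions of Caracciolo, Lucibello, Parisi and Sicuro and of Benedetto, Caglioti, Caracciolo, D'Achille, Sicuro and Sportiello. The expansion is uniform in the ratio of the sample sizes, covers transport to the common law, and extends to compact Riemannian surfaces. We also find the limit law of the cost, and show that the expansion can fail for densities that are only continuous.
\end{abstract}

\maketitle

\section{Introduction}

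The Euclidean assignment problem asks for the cheapest way of pairing two families of points. With random points it is a basic model in geometric probability and in the physics of disordered systems. Let $(X_i,Y_i)_{i\ge1}$ be independent points with common law $\rho$ on $\Omega\subseteq\R^2$, and set
\[
\mu_n=\frac1n\sum_{i=1}^n\delta_{X_i},\qquad \lambda_m=\frac1m\sum_{j=1}^m\delta_{Y_j},\qquad \lambda_\infty=\rho .
\]
If $W$ is the quadratic Wasserstein distance, then $nW^2(\mu_n,\lambda_n)$ is the minimum of $\sum_i|X_i-Y_{\sigma(i)}|^2$ over permutations $\sigma$.

For uniform points this cost is of order $\log n$, as discovered by Ajtai, Koml\'os and Tusn\'ady \cite{AKT}. From a linearization of the Monge--Amp\`ere equation and from simulations, Caracciolo, Lucibello, Parisi and Sicuro \cite{CLPS} predicted that on the unit flat torus
\begin{equation}\label{eq:CLPS}
n\,\EE W^2(\mu_n,\lambda_n)=\frac{\log n}{2\pi}+\mathrm{constant}+o(1).
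\end{equation}
The first term is now well understood. It was established by Ambrosio, Stra and Trevisan \cite{AST}. Ambrosio, Goldman and Trevisan \cite{AGT} then proved a conjecture of \cite{BeCa}: on a bounded connected Lipschitz domain, with a H\"older continuous density bounded away from zero,
\begin{equation}\label{eq:AGT}
n\,\EE W^2(\mu_n,\lambda_m)=\Big(1+\frac nm\Big)\frac{|\Omega|}{4\pi}\log n+o(\log n),\qquad n\le m\le\infty .
\end{equation}
The leading term for other powers of the distance on the torus was recently obtained in \cite{AGGT}.

Less is known about the remainder. For uniform points on closed surfaces, Ambrosio and Glaudo \cite{AG} bounded it by $O(\sqrt{\log n\log\log n})$. For $m=\infty$ on the flat torus, Goldman, Huesmann and Otto \cite{GHO23} reached $O(\log\log n)$, and a sharpening in that same setting is announced in the preprint \cite{torus}. Again for $m=\infty$ on the torus, Feng and Mordant \cite{FM} found the limit law of the cost centred at its mean, following work of Ledoux \cite{Led} on smoothed empirical measures. On the heuristic side, Benedetto et al.\ \cite{B6} argued that the remainder on a surface is given by the Robin mass plus a universal function of $n$, which their simulations suggest is asymptotically constant. To our knowledge, convergence of the remainder has not been proved in any two-dimensional geometry.

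\subsection*{Main results}
We prove these predictions under exactly the hypotheses of \eqref{eq:AGT}. Let $G$ be the Green function of the linearized problem,
\[
-\nabla\cdot(\rho\nabla G(\cdot,y))=\delta_y-\rho,\qquad \int_\Omega G(\cdot,y)\rho=0,
\]
with null Neumann boundary conditions. Define the Robin function $R$ and the constant $K$ by
\begin{gather}
R(y)=\lim_{x\to y}\Big(G(x,y)+\frac{\log|x-y|}{2\pi\rho(y)}\Big),\label{eq:robin}\\
K(\Omega,\rho)=\int_\Omega R\rho+\frac1{4\pi}\int_\Omega\log\rho .\notag
\end{gather}
They are well defined by Lemma~\ref{lem:green}.

\begin{theorem}\label{thm:mean}
There is a continuous function $\cc:[0,1]\to\R$ with the following property. Let $\Omega\subseteq\R^2$ be a bounded connected Lipschitz domain and let $\rho$ be a H\"older continuous probability density on $\Omega$ with $\inf\rho>0$. Then there are $C,c>0$ such that, for all $n\ge1$ and $n\le m\le\infty$,
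\[
\left|n\,\EE W^2(\mu_n,\lambda_m)-\Big(1+\frac nm\Big)\Big(\frac{|\Omega|}{4\pi}\log n+K(\Omega,\rho)\Big)-|\Omega|\,\cc\Big(\frac nm\Big)\right|\le Cn^{-c}.
\]
\end{theorem}

The same holds, with the same $\cc$, on compact Riemannian surfaces (Theorem~\ref{thm:surf}). This proves \eqref{eq:CLPS}. For $|\Omega|=1$ and $\rho=1$ the number $K$ is the Robin mass, so we also obtain the predictions of \cite{B6} for two samples and for one sample against the uniform measure.

The proof describes the random cost as well. List the points $X_1,\dots,X_n,Y_1,\dots,Y_m$ as $(Z_i)$, give the charge $q_i=1/n$ to the first $n$ and $q_i=-1/m$ to the others, and set
\begin{equation}\label{eq:U}
U_{n,m}=n\sum_{i\ne j}q_iq_jG(Z_i,Z_j).
\end{equation}
For $m=\infty$ only the points $X_i$ are kept.

\begin{theorem}\label{thm:fluct}
In the setting of Theorem~\ref{thm:mean},
\[
\EE\left|nW^2(\mu_n,\lambda_m)-n\,\EE W^2(\mu_n,\lambda_m)-U_{n,m}\right|\le Cn^{-c}.
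\]
\end{theorem}

For $m=\infty$ and uniform points on the torus, convergence of this difference to zero in $L^2$ is due to \cite{FM}. Our two theorems together give a limit law with an explicit centring.

\begin{corollary}\label{cor:law}
Let $(\Lambda_j)_{j\ge1}$ be the nonzero Neumann eigenvalues of $-\rho^{-1}\nabla\cdot(\rho\nabla)$ and let $(\xi_j)$ be independent standard Gaussian variables. If $n\to\infty$, $m\ge n$ and $n/m\to\tau$, then $nW^2(\mu_n,\lambda_m)-(1+\frac nm)\frac{|\Omega|}{4\pi}\log n$ converges in law to
\[
|\Omega|\,\cc(\tau)+(1+\tau)\Big(K(\Omega,\rho)+\sum_{j\ge1}\frac{\xi_j^2-1}{\Lambda_j}\Big).
\]
\end{corollary}

Finally, some quantitative regularity of the density is necessary.

\begin{proposition}\label{prop:fail}
For every bounded connected Lipschitz domain $\Omega$ there is a strictly positive continuous probability density on $\overline\Omega$ for which $n\,\EE W^2(\mu_n,\lambda_n)-\frac{|\Omega|}{2\pi}\log n$ is unbounded.
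\end{proposition}

\subsection*{Idea of the proof}
As in \cite{BaBo,BeCa,GT,AGT}, we separate the fluctuations of the number of points in small cells from the positions of the points inside the cells. The triangle inequality is too wasteful here, and we show instead that the two costs add up. The samples are coupled with \emph{stratified} samples, which have a prescribed number of points per cell and are independent of the cell counts. The counts then act as a deterministic perturbation of the density, which we undo by applying a smooth map to one sample. This changes the quadratic cost by a computable amount; the computation is related to the orthogonality behind the harmonic approximation of \cite{GHO21}. The main observation is that the map barely changes the \emph{law} of a stratified sample, so that resampling a few points restores it. All resampling errors are absorbed by a thin diffuse background, a variant of a device from \cite{GT} and \cite[Section 5]{AGT}.

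For stratified samples we use the bracketing between the usual and the boundary transport costs. In \cite{AGT} the two were shown to agree at leading order for i.i.d.\ points; see \cite{GHT,HW} for higher dimensions. We need agreement up to a vanishing error. We obtain it by testing the Kantorovich potentials against the perturbations just described. This shows that the potentials are small, so they can be truncated at the boundary.

\subsection*{Further questions}
\begin{enumerate}
\item Our exponent $c$ is small, and we do not know the optimal one.
\item Proposition~\ref{prop:const} characterizes $\cc$ as a limit but gives no closed form. In our normalization, the simulations of \cite{B6} suggest $\cc(1)\approx0.548$ and $\cc(0)\approx0.385$.
\item We do not know which moduli of continuity of $\rho$ guarantee a convergent remainder.
\end{enumerate}

\subsection*{Structure of the paper}
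Section~\ref{sec:prel} contains the elliptic and transport estimates. Section~\ref{sec:strat} reduces the problem to stratified samples, which are studied on the square in Section~\ref{sec:square}. The two theorems are proved in Section~\ref{sec:main} and extended to surfaces in Section~\ref{sec:surf}. Sections~\ref{sec:law} and~\ref{sec:fail} prove Corollary~\ref{cor:law} and Proposition~\ref{prop:fail}.

\section{Notation and preliminary results}\label{sec:prel}

Fix $\Omega$ and $\rho$ as in Theorem~\ref{thm:mean}, and a H\"older exponent $\alpha\in(0,1)$ of $\rho$. The constants $C,c>0$, and those implicit in $\les$ and $O(\cdot)$, depend only on $\Omega$ and $\rho$, and never on $m$. We assume throughout that $n$ is large in terms of $\Omega$ and $\rho$. An absolutely continuous measure and its density are denoted by the same symbol, and $\nor{\cdot}_p$ is the norm of $L^p(\Omega)$. We put $d(x)=\operatorname{dist}(x,\partial\Omega)$ for $x\in\overline\Omega$, so that $|\{d<r\}|\les r$.

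\subsection{The negative Sobolev norm and the Green function}
For bounded $f$ with zero integral, let $u_f\in H^1(\Omega)$ satisfy $\int u_f\rho=0$ and $\int\rho\nabla u_f\cdot\nabla\varphi=\int f\varphi$ for all $\varphi\in H^1(\Omega)$. The Hilbert norm
\begin{equation}\label{eq:norm}
\nor f_{-1}^2=\int\rho|\nabla u_f|^2=\sup_\varphi\Big\{2\int f\varphi-\int\rho|\nabla\varphi|^2\Big\}
\end{equation}
is equivalent to the usual $H^{-1}$ norm. By \cite[Lemma 2.1]{AGT}, every bounded probability density $\nu$ satisfies
\begin{equation}\label{eq:log}
\nor{\nu-\rho}_{-1}^2\les\log(2+\nor\nu_\infty).
\end{equation}

We use Meyers' estimate for the Neumann problem on Lipschitz domains \cite{Gr,GM}. It states that for all $p>2$ close enough to $2$, with conjugate exponent $p'$, and all $u\in H^1(\Omega)$,
\begin{equation}\label{eq:meyers}
\nor{\nabla u}_p\les\sup\Big\{\int\rho\nabla u\cdot\nabla\varphi:\ \varphi\in H^1(\Omega),\ \nor{\nabla\varphi}_{p'}\le1\Big\}.
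\end{equation}
We fix such a $p$ with $\beta=1-2/p<\min\{\alpha,1/2\}$. Then $W^{1,p}(\Omega)\subseteq C^\beta(\overline\Omega)$ and $d^{-\beta}\in L^2(\Omega)$.

\begin{lemma}\label{lem:green}
For each $y\in\Omega$ there is $w_y$ with $\nor{w_y}_{W^{1,p}}\les d(y)^{-\beta}$ such that
\[
G(x,y)=\frac1{2\pi\rho(y)}\log_+\frac{d(y)}{|x-y|}+w_y(x)
\]
satisfies $\int G(\cdot,y)\rho=0$ and $\int\rho\nabla G(\cdot,y)\cdot\nabla\varphi=\varphi(y)-\int\varphi\rho$ for all $\varphi\in W^{1,p}(\Omega)$.
\end{lemma}

\begin{proof}
Call $\Gamma$ the logarithmic term, let $B=B(y,d(y))$, and denote averages by subscripts. Since $\rho(y)\int\nabla\Gamma\cdot\nabla\varphi=\varphi(y)-\varphi_{\partial B}$, we have to solve
\[
\int\rho\nabla w_y\cdot\nabla\varphi=(\varphi_{\partial B}-\varphi_B)+\Big(\varphi_B-\int\varphi\rho\Big)-\int(\rho-\rho(y))\nabla\Gamma\cdot\nabla\varphi .
\]
Each term on the right is $O(d(y)^{-\beta}\nor{\nabla\varphi}_{p'})$. The first is at most $Cd(y)^{-1}\int_B|\nabla\varphi|$. For the second, use the Sobolev inequality $\nor{\varphi-\int\varphi\rho}_{2/\beta}\les\nor{\nabla\varphi}_{p'}$. For the third, note that $|\cdot-y|^{\alpha-1}$ is bounded in $L^p$. Now apply \eqref{eq:meyers}, and fix the additive constant by $\int w_y\rho=-\int\Gamma\rho=O(1)$.
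\end{proof}

Taking $\varphi=u_f$ gives $u_f(y)=\int G(\cdot,y)f$. Hence $G$ is symmetric and $\nor f_{-1}^2=\iint G(x,y)f(x)f(y)$. The lemma also shows that the limit \eqref{eq:robin} exists, and that
\begin{gather}
|R(y)|+\nor{G(\cdot,y)}_{W^{1,3/2}}\les d(y)^{-\beta},\label{eq:Gbound}\\
G(x,y)=-\frac{\log|x-y|}{2\pi\rho(y)}+R(y)+O\Big(\frac{|x-y|^\beta}{d(y)^\beta}\Big)\quad\text{if }|x-y|\le d(y).\label{eq:Gexp}
\end{gather}
In particular $R\in L^2(\Omega)$ and $G\in L^2(\Omega\times\Omega)$.

\begin{lemma}\label{lem:smooth}
Let $\int f=0$, $\nor f_\infty\le1$, and let $\kappa>0$ be small. There are $\tilde u\in C^\infty(\R^2)$ and a smooth vector field $v$ supported in $\{d\ge\kappa\}$ such that
\begin{gather*}
\nor{\nabla\tilde u-\nabla u_f}_2+\nor{v-\nabla u_f}_2\les\kappa^c,\\
|v|+|\nabla\tilde u|\les\kappa^{-1},\qquad |\nabla v|+|\nabla^2\tilde u|\les\kappa^{-2}\qquad\text{on }\R^2 .
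\end{gather*}
\end{lemma}

\begin{proof}
By \eqref{eq:meyers}, $u_f$ has an extension bounded in $W^{1,p}(\R^2)\subseteq L^\infty(\R^2)$. Let $\tilde u$ be its mollification at scale $\kappa$. Let $v=\zeta\nabla\tilde u$, where $\zeta$ is a cut-off supported in $\{d\ge\kappa\}$, equal to $1$ on $\{d\ge2\kappa\}$, with $|\nabla\zeta|\les1/\kappa$. The pointwise bounds follow. Put $r=\kappa^{\alpha/4}$. If $d(x)>r$, the interior Schauder estimate \cite[Theorem 8.32]{GiTr} bounds the $C^\alpha$ seminorm of $\nabla u_f$ on $B(x,r/2)$ by $Cr^{-2}$. Thus $v=\nabla\tilde u=\nabla u_f+O(\kappa^{\alpha/2})$ on $\{d>r\}$. On $\{d\le r\}$ all three fields have $L^2$ norm $O(r^{\beta/2})$, by H\"older's inequality.
\end{proof}

\subsection{Optimal transport}
For positive measures of equal mass, $W_q^q(\nu,\nu')$ is the minimum of $\int|x-y|^qd\pi$ over their couplings, and $W=W_2$. For an open square $Q$, the boundary cost $Wb_Q^2(\nu,\nu')$ of \cite{FG} is the minimum of $\int|x-y|^2d\pi$ over positive measures on $\overline Q\times\overline Q$ whose marginals agree with $\nu$ and $\nu'$ in $Q$. Both $W$ and $Wb_Q$ satisfy the triangle inequality. Adding plans gives
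\begin{equation}\label{eq:sub}
W^2\Big(\sum_i\nu_i,\sum_i\nu_i'\Big)\le\sum_iW^2(\nu_i,\nu_i'),
\end{equation}
and likewise for $W_4^4$ and $Wb_Q^2$. In particular, adding the same measure to both arguments cannot increase these costs. Stopping the transport at the boundaries of disjoint squares gives \cite[Section 2.2]{AGT}
\begin{equation}\label{eq:super}
W^2(\nu,\nu')\ge\sum_QWb_Q^2(\nu,\nu').
\end{equation}

We need two known upper bounds. If $\nu_N$ is the empirical measure of $N$ independent uniform points in the unit square, then \cite{AKT,TY}
\begin{equation}\label{eq:AKT}
\big(\EE W^2(\nu_N,1)\big)^2\le\EE W_4^4(\nu_N,1)\les\Big(\frac{\log(N+1)}N\Big)^2 .
\end{equation}
Moreover, by \eqref{eq:AGT},
\begin{equation}\label{eq:apriori}
\EE W^2(\mu_n,\rho)+\EE W^2(\lambda_m,\rho)\les\frac{\log n}n,\qquad m\ge n.
\end{equation}

\subsection{Two stability estimates}
A thin common background has little effect on the cost. Once it is present, changing a small fraction of the points has little effect either.

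\begin{lemma}\label{lem:back}
Let $\nu,\nu',\nu_0$ be positive measures of equal mass and let $0\le b\le t\nu_0$. Then
\[
0\le W^2(\nu,\nu')-W^2(\nu+b,\nu'+b)\le2\sqrt t\,\big(W(\nu,\nu_0)+W(\nu',\nu_0)\big)^2 .
\]
For measures on $Q$, the same bounds hold for $Wb_Q^2(\nu,\nu')-Wb_Q^2(\nu+b,\nu'+b)$.
\end{lemma}

\begin{proof}
By \eqref{eq:sub}, $W(\nu+t\nu,\nu+t\nu_0)\le\sqrt t\,W(\nu,\nu_0)$, and similarly for $\nu'$. Hence
\begin{align*}
W(\nu,\nu')\ge W(\nu+b,\nu'+b)&\ge W(\nu+t\nu_0,\nu'+t\nu_0)\\
&\ge\sqrt{1+t}\,W(\nu,\nu')-\sqrt t\,\big(W(\nu,\nu_0)+W(\nu',\nu_0)\big).
\end{align*}
The claim follows because $W(\nu,\nu')\le W(\nu,\nu_0)+W(\nu',\nu_0)$. Since $Wb_Q\le W$, the same argument applies to $Wb_Q$.
\end{proof}

\begin{lemma}\label{lem:resample}
Let $(\omega_i)$ be finitely many independent random signed measures on $\Omega$ with deterministic total masses. Let $\nu,\nu'$ be random positive measures on $\Omega$ of mass at most $2$, with $\nu'\ge\theta\rho/2$ for some $\theta>0$ and $\nu-\nu'=\sum_i(\omega_i-\EE\omega_i)$. Then
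\[
\EE W^2(\nu,\nu')\les\frac1{n^2}+\frac{\log n}\theta\sum_i\EE\big[|\omega_i|(\Omega)^2\big].
\]
\end{lemma}

\begin{proof}
Recall from \cite{Pe} and \cite[Lemma 2.2]{AGT} that densities $b,b'\ge0$ of equal mass satisfy
\begin{equation}\label{eq:peyre}
W^2(b,b')\les\frac{\nor{b-b'}_{-1}^2}{\inf_\Omega b'} .
\end{equation}
Let $S$ be the linear operator that spreads $\delta_x$ uniformly on $B(x,1/n)\cap\Omega$. These sets have area comparable to $n^{-2}$. Hence $S\nu'\ge c\theta$, and $\nor{S\delta_x-\rho}_{-1}^2\les\log n$ by \eqref{eq:log}. As $S$ moves mass by at most $1/n$, \eqref{eq:peyre} gives $W^2(\nu,\nu')\les n^{-2}+\theta^{-1}\nor{S(\nu-\nu')}_{-1}^2$. Finally, by independence,
\[
\EE\nor{S(\nu-\nu')}_{-1}^2\le\sum_i\EE\nor{S\omega_i-\omega_i(\Omega)\rho}_{-1}^2\les\log n\sum_i\EE\big[|\omega_i|(\Omega)^2\big].\qedhere
\]
\end{proof}

\section{Reduction to stratified samples}\label{sec:strat}

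\begin{definition}\label{def:strat}
A \emph{stratification} with mesh $h$ consists of a finite family $\cP$ of disjoint open squares $P\subseteq\Omega$ of side $h$, called cells, of numbers $\rho_P\in[\inf_\Omega\rho,\inf_P\rho]$, and of integers $N_P,M_P\ge n\rho_Ph^2/2$. Let $\bar\rho=\sum_P\rho_P\chi_P$, and let $X_{P,i},Y_{P,j}$ be independent points, uniform in $P$. The \emph{stratified samples} are
\[
\hm=\rho-\bar\rho+\sum_P\frac{\rho_Ph^2}{N_P}\sum_{i=1}^{N_P}\delta_{X_{P,i}},\qquad
\hl=\rho-\bar\rho+\sum_P\frac{\rho_Ph^2}{M_P}\sum_{j=1}^{M_P}\delta_{Y_{P,j}} .
\]
\end{definition}

These are probability measures with mean $\rho$, and each point carries mass at most $2/n$. By \eqref{eq:sub} and \eqref{eq:AKT} in each cell,
\begin{equation}\label{eq:stratbound}
\EE W^2(\hm,\rho)+\EE W^2(\hl,\rho)\les\frac{\log n}n .
\end{equation}
We first show that a deterministic perturbation adds its linearized energy to the cost.

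\begin{proposition}\label{prop:response}
There is $\eps_0=\eps_0(\Omega,\rho)\in(0,1/100)$ such that the following holds. Let $h,\theta\in[n^{-\eps_0},1]$, and let $f,g$ be deterministic functions with zero integral and $|f|,|g|\le n^{\eps_0-1/2}$. Set
\[
A=\hm+\theta\rho+f,\qquad B=\hl+\theta\rho+g,\qquad \Theta=\frac{\log n}n+\nor{f-g}_{-1}^2 .
\]
Then
\[
\EE\left|W^2(A,B)-\EE W^2(\hm,\hl)-\nor{f-g}_{-1}^2\right|\les(\sqrt\theta+h)\,\Theta .
\]
\end{proposition}

\begin{proof}
We take $\eps_0\le\alpha/100$ and decrease it at the end; the exponents $c$ below do not depend on it. Put $L=n^{\eps_0-1/2}$ and $\varrho=(1+\theta)\rho$. For large $n$ we have $|f|,|g|\le\theta\rho/2$. Applying the triangle inequality through $\EE A=\varrho+f$ and $\EE B=\varrho+g$, we get from \eqref{eq:sub}, \eqref{eq:stratbound} and \eqref{eq:peyre}
\begin{equation}\label{eq:AB}
\EE W^2(A,B)\les\Theta\les L^2 .
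\end{equation}

\emph{Step 1 (Shift).} Let $u=u_{f-g}/(1+\theta)$, so that
\begin{equation}\label{eq:u}
\int\varrho\nabla u\cdot\nabla\varphi=\int(f-g)\varphi,\qquad \int\varrho|\nabla u|^2=\frac{\nor{f-g}_{-1}^2}{1+\theta}.
\end{equation}
Lemma~\ref{lem:smooth} with $\kappa=n^{-\alpha/10}$ provides $\tilde u$ and $v$ with
\begin{equation}\label{eq:v}
\begin{gathered}
\nor{\nabla\tilde u-\nabla u}_2+\nor{v-\nabla u}_2\les n^{-c}L,\qquad |v|+|\nabla\tilde u|\les\kappa^{-1}L,\\
|v|+|\nabla v|+|\nabla^2\tilde u|\les\kappa^{-2}L\le n^{-1/4}.
\end{gathered}
\end{equation}
For $t\in[0,1]$ the map $\Phi_t=\mathrm{id}+tv$ is a diffeomorphism of $\Omega$. Write $\Phi=\Phi_1$. Expanding the square and applying Taylor's formula to $\tilde u$ gives, for all $x,y\in\Omega$,
\begin{multline}\label{eq:point}
|x-\Phi(y)|^2=|x-y|^2-2\big(\tilde u(x)-\tilde u(y)\big)+|v(y)|^2\\
+O\big(n^{-1/4}|x-y|^2+|v(y)-\nabla\tilde u(y)|\,|x-y|\big).
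\end{multline}
Among the couplings of $A$ and $B$, let $\pi_1$ minimize $\int|x-y|^2d\pi$ and let $\pi_2$ minimize $\int|x-\Phi(y)|^2d\pi$. The second minimum is $W^2(A,\Phi_\sharp B)$. By Minkowski's inequality both plans satisfy
\[
\Big(\int|x-y|^2d\pi_i\Big)^{1/2}\le V:=W(A,B)+2\nor v_{L^2(B)} .
\]
The integrals of $\tilde u(x)-\tilde u(y)$ and $|v(y)|^2$ do not depend on the coupling. Integrating \eqref{eq:point} against $\pi_1$ and against $\pi_2$ therefore yields
\begin{multline*}
\Big|W^2(A,\Phi_\sharp B)-W^2(A,B)+2\int\tilde u\,d(A-B)-\int|v|^2dB\Big|\\
\les n^{-1/4}V^2+V\nor{v-\nabla\tilde u}_{L^2(B)} .
\end{multline*}
Since $\EE B\les1$, \eqref{eq:AB} and \eqref{eq:v} show that the right-hand side has expectation $O(n^{-c}L^2)$. By \eqref{eq:u} and \eqref{eq:v}, both $\int\tilde u(f-g)$ and $\int|v|^2(\varrho+g)$ equal $\int\varrho|\nabla u|^2+O(n^{-c}L^2)$. Thus
\begin{equation}\label{eq:shift}
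\EE W^2(A,B)=\EE W^2(A,\Phi_\sharp B)+\frac{\nor{f-g}_{-1}^2}{1+\theta}+O(n^{-c}L^2).
\end{equation}

\emph{Step 2 (Resampling).} The point $\Phi(Y_{P,j})$ has density $h^{-2}(1+O(n^{-1/4}))$ on $\Phi(P)$. This set contains all points of $P$ farther than $\nor v_\infty$ from $\partial P$. By maximal coupling there is a point $Y'_{P,j}$, uniform in $P$, with
\[
\PP\big(Y'_{P,j}\ne\Phi(Y_{P,j})\big)\les n^{-1/4}h^{-1}.
\]
We construct these points independently for different $(P,j)$, and independently of $\hm$. Let $\hl'$ be the stratified sample that they define. Then $(\hm,\hl')$ has the same law as $(\hm,\hl)$.

Set $b=\Phi_\sharp(\varrho+g)-\rho$. By \eqref{eq:v} and the H\"older continuity of $\rho$, we have $b=\theta\rho+O(n^{-\alpha/4})\ge\theta\rho/2$. Moreover,
\[
\Phi_\sharp B-(\hl'+b)=\sum_{P,j}(\omega_{P,j}-\EE\omega_{P,j}),\qquad
\omega_{P,j}=\frac{\rho_Ph^2}{M_P}\big(\delta_{\Phi(Y_{P,j})}-\delta_{Y'_{P,j}}\big).
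\]
The squares of the weights sum to at most $2/n$, so Lemma~\ref{lem:resample} gives
\begin{equation}\label{eq:res1}
\EE W^2(\Phi_\sharp B,\hl'+b)\les\theta^{-1}h^{-1}n^{-5/4}\log n\les\theta^{-1}n^{-1/4}L^2 .
\end{equation}

Next we compare $b$ with $b'=\theta\rho+f$. Differentiating $\int\varphi(\Phi_t)(\varrho+g)$ in $t$ and using \eqref{eq:u}, we find for smooth $\varphi$
\[
\int(b-b')\varphi=\int(J-\varrho\nabla u)\cdot\nabla\varphi,\qquad
J=\int_0^1\frac{(\varrho+g)v}{\det\nabla\Phi_t}\circ\Phi_t^{-1}\,dt .
\]
By \eqref{eq:v}, $|J-\varrho v|\les n^{-\alpha/4}\nor v_\infty\les n^{-c}L$. Hence $\nor{b-b'}_{-1}\les n^{-c}L$. Together with \eqref{eq:sub}, \eqref{eq:peyre} and \eqref{eq:res1}, this gives
\begin{equation}\label{eq:res2}
\EE W^2(\Phi_\sharp B,\hl'+b')\les\theta^{-1}n^{-c}L^2 .
\end{equation}

\emph{Step 3 (Conclusion).} We have $A=\hm+b'$ and $0\le b'\le2\theta\rho$. By Lemma~\ref{lem:back} and \eqref{eq:stratbound},
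\[
\EE W^2(A,\hl'+b')=\EE W^2(\hm,\hl)+O(\sqrt\theta\,\Theta).
\]
We combine this with \eqref{eq:res2}, using the triangle and Cauchy--Schwarz inequalities, and then with \eqref{eq:shift}. The result is
\[
\EE W^2(A,B)=\EE W^2(\hm,\hl)+\nor{f-g}_{-1}^2+O\big(\sqrt\theta\,\Theta+\theta^{-1}n^{-c}L^2\big).
\]
If $\eps_0\le c/4$, then $\theta^{-1}n^{-c}L^2\le h/n\le h\Theta$.

It remains to prove concentration, for which we argue as in \cite[Remark 4.7]{AST}. The vector of all the points is uniform on a cube of side $h$, and $W(A,B)$ is a $2n^{-1/2}$-Lipschitz function of it. The Poincar\'e inequality on a cube has a dimension-free constant, so $\operatorname{Var}W(A,B)\les h^2/n$. With \eqref{eq:AB} we obtain $\EE|W^2(A,B)-\EE W^2(A,B)|\les h\sqrt{\Theta/n}\le h\Theta$.
\end{proof}

We now apply this with the perturbations produced by the cell counts. Let
\[
a=-\int_{(0,1)^2}\int_{(0,1)^2}\log|x-y|\,dx\,dy .
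\]

\begin{proposition}\label{prop:reduce}
Let $n\le m<\infty$. Consider a stratification with mesh $h\ge n^{-\eps_0/2}$ such that $P_0=\Omega\setminus\bigcup_{P\in\cP}P$ is negligible or has area at least $h^2$. Assume that for some $\eta\in[h^\alpha,1/2]$ and all $P\in\cP$,
\begin{equation}\label{eq:eta}
\int(\rho-\bar\rho)\le\eta,\qquad\Big|\frac{N_P}{n\rho_Ph^2}-1\Big|\le\eta,\qquad\Big|\frac{M_P}{m\rho_Ph^2}-1\Big|\le\eta .
\end{equation}
Then $\EE|nW^2(\mu_n,\lambda_m)-U_{n,m}-T|\les\eta^c\log n$, where
\begin{equation}\label{eq:T}
T=n\,\EE W^2(\hm,\hl)+\Big(1+\frac nm\Big)\Big(\frac{|\Omega|}{2\pi}(a-\log h)+\int R\rho\Big).
\end{equation}
\end{proposition}

\begin{proof}
\emph{Step 1 (Cell counts).} Let $\cP^+$ be $\cP$ together with $P_0$, if the latter is not negligible. For $P\in\cP^+$ put $\rho^P=\rho\chi_P/\rho(P)$. Let $\mathcal F$ be the $\sigma$-algebra recording which element of $\cP^+$ contains each sample point, and set
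\[
f=\sum_{P\in\cP^+}\mu_n(P)\rho^P-\rho,\qquad g=\sum_{P\in\cP^+}\lambda_m(P)\rho^P-\rho .
\]
By \eqref{eq:log}, $\nor{\rho^P-\rho}_{-1}^2\les\log n$. Hence $\nor{f-g}_{-1}^2\les\log n$ surely, and by independence
\begin{equation}\label{eq:E}
n\,\EE\nor{f-g}_{-1}^2=\Big(1+\frac nm\Big)\mathcal E,\qquad \mathcal E=\sum_{P\in\cP^+}\rho(P)\nor{\rho^P-\rho}_{-1}^2\les\log n .
\end{equation}
Let $\mathcal G\in\mathcal F$ be the event that $|f|,|g|\le n^{\eps_0-1/2}$. Since $\rho(P)\ge cn^{-\eps_0}$, Chernoff's bound gives $\PP(\mathcal G^c)\les h^{-2}\exp(-cn^{\eps_0})$. We may therefore disregard $\mathcal G^c$ in the next step.

\emph{Step 2 (Coupling).} Condition on $\mathcal F$. The points $X_i$ are then independent, and those in $P$ have law $\rho^P$. For $P\in\cP$ this law is within $O(h^\alpha)$ of the uniform one in total variation. In each cell, pair $\min\{n\mu_n(P),N_P\}$ of them with points $X_{P,i}$ by independent maximal couplings, and draw the remaining $X_{P,i}$ independently. Do the same for the second sample. Conditionally on $\mathcal F$, the pair $(\hm,\hl)$ has the law of Definition~\ref{def:strat}.

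Let $\theta=\sqrt\eta$ and define $A,B$ as in Proposition~\ref{prop:response}. Then
\[
(\mu_n+\theta\rho)-A=\sum_i\big(\omega_i-\EE[\omega_i\,|\,\mathcal F]\big),
\]
with one $\omega_i$ for each pair (a difference of two weighted atoms) and one for each unpaired point (a single signed atom). We always have $|\omega_i|(\Omega)\le3/n$, and $|\omega_i|(\Omega)\le2\eta/n$ for a pair whose points coincide. By \eqref{eq:eta}, the expected number of unpaired points is
\[
n\rho(P_0)+\sum_{P\in\cP}\EE|n\mu_n(P)-N_P|\le2\eta n+\sum_{P\in\cP}\sqrt{n\rho(P)}\les\eta n+\frac{\sqrt n}h\les\eta n .
\]
Thus $\EE\sum_i|\omega_i|(\Omega)^2\les\eta/n$. The corresponding bound for the second sample is $\eta/m\le\eta/n$. Applying Lemma~\ref{lem:resample} conditionally, we obtain
\[
\EE\Big[\chi_{\mathcal G}\big(W^2(\mu_n+\theta\rho,A)+W^2(\lambda_m+\theta\rho,B)\big)\Big]\les\sqrt\eta\,\frac{\log n}n .
\]
By Lemma~\ref{lem:back}, \eqref{eq:apriori} and the triangle and Cauchy--Schwarz inequalities, it follows that $\EE[\chi_{\mathcal G}|W^2(\mu_n,\lambda_m)-W^2(A,B)|]\les\eta^{1/4}n^{-1}\log n$. Proposition~\ref{prop:response}, also applied conditionally, and \eqref{eq:E} now give
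\begin{equation}\label{eq:split}
n\,\EE\left|W^2(\mu_n,\lambda_m)-\EE W^2(\hm,\hl)-\nor{f-g}_{-1}^2\right|\les\eta^{1/4}\log n .
\end{equation}

\emph{Step 3 (Diagonal terms).} Let $\bar G$ be equal on each $P\times P'$, with $P,P'\in\cP^+$, to the average of $G$ with respect to $\rho^P\otimes\rho^{P'}$. Then
\[
n\nor{f-g}_{-1}^2=n\sum_{i,j}q_iq_j\bar G(Z_i,Z_j).
\]
The sum of the terms with $i=j$ has mean $(1+n/m)\mathcal E$ and standard deviation $O(n^{-1/2}\log n)$. If $P\in\cP$ and $d\ge\sqrt h$ on $P$, then \eqref{eq:Gexp} and $\rho^P=h^{-2}(1+O(h^\alpha))$ give
\[
\rho(P)\nor{\rho^P-\rho}_{-1}^2=\int_P\int_PG(x,y)\rho^P(x)\rho(y)=\frac{|P|}{2\pi}(a-\log h)+\int_PR\rho+O(|P|h^c).
\]
The other elements of $\cP^+$ have total area $O(\sqrt h+\eta)$. Using \eqref{eq:log} for them, and $R\in L^2$, we get
\begin{equation}\label{eq:Eexp}
\mathcal E=\frac{|\Omega|}{2\pi}(a-\log h)+\int R\rho+O(\eta^c\log n).
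\end{equation}

\emph{Step 4 (Off-diagonal terms).} For a symmetric kernel $H$ with $\int H(\cdot,y)\rho=0$, let $U[H]$ be the sum \eqref{eq:U} with $H$ in place of $G$. Terms indexed by different unordered pairs are orthogonal, so
\begin{equation}\label{eq:Uvar}
\EE U[H]=0,\qquad\EE U[H]^2\le8\nor H_{L^2(\rho\otimes\rho)}^2 .
\end{equation}
Let $\Pi$ be the orthogonal projection of $L^2(\rho)$ onto the functions that are constant on each element of $\cP^+$. The Sobolev--Poincar\'e inequality in the cells, and the embedding $W^{1,3/2}(\Omega)\subseteq L^6(\Omega)$ for $P_0$, give
\[
\nor{\varphi-\Pi\varphi}_2\les\big(h^{2/3}+|P_0|^{1/3}\big)\nor\varphi_{W^{1,3/2}} .
\]
The kernel $\bar G$ is obtained by applying $\Pi$ to $G$ in both variables. By symmetry and \eqref{eq:Gbound}, $\nor{G-\bar G}_{L^2(\rho\otimes\rho)}\les\eta^{1/3}$. Hence $\EE|U[\bar G]-U_{n,m}|\les\eta^{1/3}$. Inserting this and Step 3 in \eqref{eq:split} ends the proof.
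\end{proof}

\section{The usual and boundary costs of stratified samples on the square}\label{sec:square}

In this section $\Omega=(0,1)^2$, $\rho=1$ and $\alpha=1/2$, so all constants are universal. We write $Wb=Wb_\Omega$, and $\eps_1$ for half of the exponent $\eps_0$ of this domain. Given integers $k$ and $N\le M$, divide the square into $k^2$ equal cells and take $\rho_P=1$, $N_P=N$, $M_P=M$. Define
\[
F_k(N,M)=k^2N\,\EE W^2(\hm,\hl),\qquad Fb_k(N,M)=k^2N\,\EE Wb^2(\hm,\hl),
\]
and $\gamma(N,M)=\inf_kF_k(N,M)$. By \eqref{eq:super}, \eqref{eq:sub} and scaling, $Fb_k\le F_{jk}\le F_j$ for all $j,k$. With \eqref{eq:AKT} this gives
\begin{equation}\label{eq:bracket}
0\le Fb_k\le\gamma\le F_k\les\log(N+1).
\end{equation}

\begin{proposition}\label{prop:DN}
If $N$ is large, $M\ge N$ and $k\le N^{\eps_1}$, then
\[
F_k(N,M)-Fb_k(N,M)\les k^{-1/24}(\log N)^2 .
\]
\end{proposition}

\begin{proof}
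Put $n=k^2N\le N^2$, $h=\theta=1/k$, $A=\hm+\theta$ and $B=\hl+\theta$. Choose, measurably in the points, Lipschitz Kantorovich potentials $\phi,\psi$ on $\overline\Omega$:
\begin{equation}\label{eq:kant}
\phi(x)-\psi(y)\le\tfrac12|x-y|^2,\qquad\int\phi\,dA-\int\psi\,dB=\tfrac12W^2(A,B),\qquad\int_\Omega\phi=0 .
\end{equation}
The inequality is an equality on the support of an optimal plan. There $\nabla\phi(x)=x-y$ whenever $\phi$ is differentiable at $x\in\Omega$. Since $A\ge\theta$,
\begin{equation}\label{eq:grad}
\theta\nor{\nabla\phi}_2^2\le W^2(A,B)\le W^2(\hm,\hl).
\end{equation}

\emph{Step 1 (The potentials are small).} Let $t=k^{-1/4}n^{-1/2}$. Fix a cell $P$, let $\phi_P$ be the average of $\phi$ on it, and set $f_\pm=\pm t(k^2\chi_P-1)$. The pair $(\phi,\psi)$ is admissible in the dual problem for $A+f_\pm$ and $B$, so
\[
\pm2t\phi_P\le W^2(A+f_\pm,B)-W^2(A,B).
\]
We have $|f_\pm|\le n^{\eps_0-1/2}$, and $\nor{f_\pm}_{-1}^2\les t^2\log n$ by \eqref{eq:log}. Proposition~\ref{prop:response}, applied to $(f_\pm,0)$ and to $(0,0)$, bounds the $L^1(\PP)$ norm of the right-hand side by $Ct^2\log n$. Hence $\EE|\phi_P|\les t\log n$. By the Poincar\'e inequality in the cells, \eqref{eq:grad} and \eqref{eq:stratbound},
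\[
\EE\nor\phi_1\les t\log n+k^{-1}\sqrt{kn^{-1}\log n}\les t\log n .
\]
By \eqref{eq:kant}, $\phi\le\psi$ and
\[
\theta\int_\Omega(\psi-\phi)\le\int\phi\,d\hm-\int\psi\,d\hl\le\tfrac12W^2(\hm,\hl).
\]
As $k/n\le t$, it follows that $\EE\nor\psi_1\les t\log n$ as well.

We transfer these bounds to $A$ and $B$. We have
\begin{align*}
\int\psi_+dB&\le\int\phi_+dA\le(1+\theta)\int_\Omega\psi_++\tfrac12W^2(A,1+\theta),\\
\int\phi_-dA&\le\int\psi_-dB\le(1+\theta)\int_\Omega\phi_-+\tfrac12W^2(1+\theta,B).
\end{align*}
In each line, the first inequality holds because $\psi(y)\le\phi(x)$ on the support of an optimal plan. The second follows by integrating the constraint in \eqref{eq:kant} against an optimal coupling with the constant density $1+\theta$. By \eqref{eq:stratbound} we conclude that
\begin{equation}\label{eq:small}
\EE\Big[\int|\phi|\,dA+\int|\psi|\,dB\Big]\les t\log n .
\end{equation}

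\emph{Step 2 (Truncation).} Let $r=k^{-1/12}$ and $D(x)=rn^{-1/2}d(x)$, so that $|D(x)-D(y)|\le\frac12|x-y|^2+r^2/n$. Writing $\med$ for the median of three numbers, split $\phi=\phi'+\phi''$ with
\[
\phi'=\med(-D,\phi,D),\qquad\phi''=\med(\phi-D,0,\phi+D),
\]
and split $\psi$ in the same way. Let $\mathcal B$ be the set of $(x,y)$ such that $|\phi(x)|>D(x)$ or $|\psi(y)|>D(y)$. Since $\med(s_1,s_2,s_3)-\med(s_1',s_2',s_3')\le\max_i(s_i-s_i')$,
\[
\phi'(x)-\psi'(y)\le\tfrac12|x-y|^2+\frac{r^2}n,\qquad
\phi''(x)-\psi''(y)\le|x-y|^2\chi_{\mathcal B}(x,y)+\frac{r^2}n .
\]
The functions $\phi',\psi'$ vanish on $\partial\Omega$. We integrate the first inequality against an optimal plan for $Wb(A,B)$ that does not charge $\partial\Omega\times\partial\Omega$; such a plan has mass at most $4$. We integrate the second against an optimal coupling $\pi$ for $W_4(A,B)$. Adding the results and using \eqref{eq:kant},
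\[
W^2(A,B)\le Wb^2(A,B)+2\pi(\mathcal B)^{1/2}W_4^2(A,B)+Cr^2/n .
\]

\emph{Step 3 (Conclusion).} Treating separately the points with $d<r$, and using Markov's inequality and \eqref{eq:small} for the others, we find
\[
\EE\pi(\mathcal B)\les r+\frac{t\log n}{r^2n^{-1/2}}\les r\log n .
\]
By subadditivity and \eqref{eq:AKT} in each cell, $\EE W_4^4(A,B)\les(n^{-1}\log n)^2$. Therefore $n\,\EE[W^2(A,B)-Wb^2(A,B)]\les r^{1/2}(\log n)^{3/2}$. By Lemma~\ref{lem:back}, removing the background changes the left-hand side by $O(k^{-1/2}\log n)$.
\end{proof}

The universal function $\cc$ is obtained by comparing different meshes.

\begin{proposition}\label{prop:const}
There is a continuous function $\cc:[0,1]\to\R$ such that, for large real $s$ and uniformly in $\tau\in(0,1]$,
\[
\gamma\big(\lceil s\rceil,\lceil s/\tau\rceil\big)-\frac{1+\tau}{4\pi}(\log s-2a)=\cc(\tau)+O(s^{-c}).
\]
\end{proposition}

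\begin{proof}
Call the left-hand side $\cc_s(\tau)$. Let $k=\lfloor s^{\eps_1}\rfloor$, $n=\lceil k^2s\rceil$ and $m=\lceil k^2s/\tau\rceil$, so that $n/m=\tau+O(1/n)$. For $s'\in[s,2s]$ set $k'=\lfloor k\sqrt{s/s'}\rfloor$. Then $k'^2s'=n(1+O(1/k))$. The stratification with mesh $1/k'$, $N_P=\lceil s'\rceil$ and $M_P=\lceil s'/\tau\rceil$ satisfies the hypotheses of Proposition~\ref{prop:reduce} with $\eta=2k^{-1/2}$. We take expectations there, and replace $F_{k'}$ by $\gamma$ using \eqref{eq:bracket} and Proposition~\ref{prop:DN}. This gives
\[
n\,\EE W^2(\mu_n,\lambda_m)=\cc_{s'}(\tau)+(1+\tau)\Big(\frac{\log n}{4\pi}+\int R\Big)+O(s^{-c}).
\]
Since $n$ and $m$ do not depend on $s'$, we obtain $|\cc_{s'}(\tau)-\cc_s(\tau)|\les s^{-c}$ for all $s'\in[s,2s]$. Summing over dyadic scales shows that $\cc_s(\tau)$ has a limit $\cc(\tau)$, with the stated rate.

To prove continuity, note that by Proposition~\ref{prop:DN} the function $\cc$ is uniformly within $O(s^{-c})$ of
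\[
\tau\mapsto F_k\big(\lceil s\rceil,\lceil s/\tau\rceil\big)-\frac{1+\tau}{4\pi}(\log s-2a).
\]
This function is continuous at every $\tau$ for which $s/\tau$ is not an integer. It also has a limit as $\tau\to0$, because $\EE W^2(\hl,1)\to0$ as $M\to\infty$. Letting $s\to\infty$ along suitable values shows that $\cc$ is continuous on $(0,1]$ and extends continuously to $0$.
\end{proof}

\section{Proof of Theorems~\ref{thm:mean} and~\ref{thm:fluct}}\label{sec:main}

For bounded $n$ both statements follow from the boundedness of $\Omega$ and $\cc$ and from \eqref{eq:Uvar}. Let $n$ be large. Assume first that $m<\infty$, and put $\tau=n/m$.

\emph{Step 1 (Decomposition).} Let $k=\lfloor n^\eps\rfloor$ with $\eps=\min\{\eps_0,\eps_1\}/4$, where $\eps_0=\eps_0(\Omega,\rho)$. Consider the open squares $Q\subseteq\Omega$ of the grid of side $1/k$ on which $d\ge1/k$. Divide each of them into $k^2$ cells of side $h=k^{-2}$. Put $\rho_Q=\inf_Q\rho$ and $s_Q=n\rho_Qh^2\ge\sqrt n$, and for the cells $P\subseteq Q$ set
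\[
\rho_P=\rho_Q,\qquad N_P=N_Q=\lceil s_Q\rceil,\qquad M_P=M_Q=\lceil s_Q/\tau\rceil .
\]
We have $h^2\le|P_0|\les1/k$, and Proposition~\ref{prop:reduce} applies with $\eta=Ck^{-\alpha}$. It remains to compute the number $T$ in \eqref{eq:T}.

\emph{Step 2 (Local term).} Let $\hm_Q,\hl_Q$ be the atomic parts of $\hm,\hl$ in $Q$. They are rescaled copies of the samples of Section~\ref{sec:square}, so
\[
n\,\EE W^2(\hm_Q,\hl_Q)=|Q|\frac{s_Q}{N_Q}F_k(N_Q,M_Q),
\]
and likewise with $Wb_Q$ and $Fb_k$. The diffuse parts of $\hm$ and $\hl$ coincide, and in $Q$ they are at most $Ck^{-\alpha}\rho_Q$. We use \eqref{eq:sub} for the upper bound. For the lower bound we use \eqref{eq:super} and then Lemma~\ref{lem:back} with $\nu_0=\rho_Q\chi_Q$. This gives
\[
\sum_Q|Q|\,Fb_k(N_Q,M_Q)-Ck^{-\alpha/2}\log n\le n\,\EE W^2(\hm,\hl)\le\sum_Q|Q|\,F_k(N_Q,M_Q).
\]
Since $k\le N_Q^{\eps_1}$, we may apply \eqref{eq:bracket} and Propositions~\ref{prop:DN} and~\ref{prop:const}:
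\begin{equation}\label{eq:local}
n\,\EE W^2(\hm,\hl)=\sum_Q|Q|\Big(\frac{1+\tau}{4\pi}\big(\log(n\rho_Qh^2)-2a\big)+\cc(\tau)\Big)+O(n^{-c}).
\end{equation}

\emph{Step 3 (Conclusion).} We have $\sum_Q|Q|=|\Omega|+O(1/k)$ and $\sum_Q|Q|\log\rho_Q=\int\log\rho+O(k^{-\alpha})$. When \eqref{eq:local} is inserted in \eqref{eq:T}, the terms containing $a$ and $\log h$ cancel. Proposition~\ref{prop:reduce} therefore yields
\[
\EE\left|nW^2(\mu_n,\lambda_m)-U_{n,m}-(1+\tau)\Big(\frac{|\Omega|}{4\pi}\log n+K(\Omega,\rho)\Big)-|\Omega|\,\cc(\tau)\right|\les n^{-c}.
\]
Now let $m\to\infty$ with $n$ fixed. Then $\EE W^2(\lambda_m,\rho)\to0$, $\EE(U_{n,m}-U_{n,\infty})^2\les n/m\to0$ and $\cc(n/m)\to\cc(0)$. So the estimate also holds for $m=\infty$. Since $\EE U_{n,m}=0$, both theorems follow.\qed

\section{Extension to Riemannian surfaces}\label{sec:surf}

\begin{theorem}\label{thm:surf}
Let $\Omega$ be a compact connected smooth Riemannian surface, possibly with smooth boundary. Let $\rho$ be a strictly positive H\"older continuous probability density with respect to the area. Define $W$, $G$, $R$ and $K$ using the Riemannian distance $\sd$, gradient and area. Then Theorems~\ref{thm:mean} and~\ref{thm:fluct} hold with the same function $\cc$.
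\end{theorem}

\begin{proof}
The results of Section~\ref{sec:square} are used as they stand. We describe the changes needed in the other sections.

\emph{Step 1 (Charts).} View $\Omega$ as part of a closed surface, and cover it by finitely many discs compactly contained in isothermal charts. Remove from each disc the closures of the preceding ones, and intersect with the interior of $\Omega$. We obtain disjoint open sets $\Omega_l$ covering almost all of $\Omega$. In each of them the metric is $e^{2\sigma}|dx|^2$, with $\sigma$ smooth up to the boundary. For $y\in\Omega_l$, let $d(y)$ now be the coordinate distance to $\partial\Omega_l$. These boundaries lie in finitely many smooth curves, so again $|\{d<r\}|\les r$.

The inequalities \eqref{eq:log}, \eqref{eq:meyers}, \eqref{eq:sub}, \eqref{eq:super} and \eqref{eq:peyre} hold on $\Omega$ with their usual proofs, and \eqref{eq:apriori} is contained in \cite[Section 6 and Appendix B]{AGT}. Lemmas~\ref{lem:back} and~\ref{lem:resample} follow as before. The Dirichlet form is conformally invariant, so the proof of Lemma~\ref{lem:green} applies with the logarithm taken in the chart of $y$. In \eqref{eq:Gexp} the logarithm becomes $\log(e^{\sigma(y)}|x-y|)$. In Lemma~\ref{lem:smooth} we mollify by means of a partition of unity.

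All squares are taken in the coordinates of the sets $\Omega_l$, and stratifications are defined using the coordinate density $e^{2\sigma}\rho$. The field $v$ is supported in $\{d\ge\kappa\}$, so $\Phi_t=\mathrm{id}+tv$ is defined chart by chart.

\emph{Step 2 (Shift).} The only use of the Euclidean form of the cost in Proposition~\ref{prop:response} is \eqref{eq:point}. We claim that it holds for $\sd$, with the additional error $O(n^{-1/4}|v(y)|^2)$. After integration this error is $O(n^{-1/4}V^2)$, so the proof is otherwise unaffected. There are three cases.

If $v(y)=0$, integrate $\nabla\tilde u$ along a shortest path from $y$ to $x$. This gives $|\tilde u(x)-\tilde u(y)|\les|\nabla\tilde u(y)|\sd(x,y)+n^{-1/4}\sd(x,y)^2$, which is the claim.

If $\sd(x,y)\ge c\kappa$, then by \eqref{eq:v} each of $\sd(x,\Phi(y))^2-\sd(x,y)^2$, $\tilde u(x)-\tilde u(y)$ and $|v(y)|^2$ is $O(\kappa^{-1}L\,\sd(x,y))=O(n^{-1/4}\sd(x,y)^2)$.

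In the remaining case, for $c$ small, $x$, $y$ and $\Phi(y)$ lie in a small interior ball on which $\sd^2$ is smooth. With $z=\exp_y^{-1}x$ and $v=v(y)$, Taylor's formula gives
\begin{gather*}
\sd(x,\Phi(y))^2=|z|^2-2\langle z,v\rangle+|v|^2+O\big((|z|+|v|)|v|^2\big),\\
\tilde u(x)-\tilde u(y)=\langle z,\nabla\tilde u(y)\rangle+O(n^{-1/4}|z|^2),
\end{gather*}
and the claim follows since $|v|\les n^{-1/4}$.

\emph{Step 3 (Constants).} On a square $Q$ of side $1/k$ as in Section~\ref{sec:main}, we have $\sd(x,y)=e^{\sigma_Q}|x-y|(1+O(1/k))$, where $\sigma_Q$ is the value of $\sigma$ at the centre. The usual and boundary costs in $Q$ thus agree with those of a flat square up to a factor $1+O(1/k)$. Consequently \eqref{eq:local} holds with Riemannian areas and with $h$ replaced by the true side length $e^{\sigma_Q}h$. By the new form of \eqref{eq:Gexp}, the term $|\Omega|\log h$ in \eqref{eq:Eexp} and \eqref{eq:T} becomes $\int_\Omega\log(e^\sigma h)$. These two changes cancel up to $O(n^{-c})$, and we conclude as before.
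\end{proof}

\section{Proof of Corollary~\ref{cor:law}}\label{sec:law}

By the two theorems and the continuity of $\cc$, it suffices to find the limit law of $U_{n,m}$. This is the classical argument for degenerate $U$-statistics. Let $e_j$ be orthonormal eigenfunctions in $L^2(\rho)$. Then $G=\sum_j\Lambda_j^{-1}e_j\otimes e_j$ in $L^2(\rho\otimes\rho)$, and $\sum_j\Lambda_j^{-2}<\infty$. By the central limit theorem and the law of large numbers, any finite family of the variables
\[
U[e_j\otimes e_j]=\Big(\sqrt n\sum_iq_ie_j(Z_i)\Big)^2-n\sum_iq_i^2e_j(Z_i)^2
\]
converges jointly in law to the corresponding family of $(1+\tau)(\xi_j^2-1)$. By \eqref{eq:Uvar} the tail of the series is small in $L^2(\PP)$, uniformly in $n$ and $m$.\qed

\section{Proof of Proposition~\ref{prop:fail}}\label{sec:fail}

The strictly positive continuous probability densities on $\overline\Omega$ form a Baire space for the uniform norm. For each integer $j$, the set of those for which $n\,\EE W^2(\mu_n,\lambda_n)-\frac{|\Omega|}{2\pi}\log n\le j$ for all $n$ is closed. We show that it has empty interior. By Theorem~\ref{thm:mean}, it suffices to find smooth densities with arbitrarily large $\int R\rho$ in any neighbourhood of a given smooth positive density $\rho_0$.

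Fix $\delta\in(0,1/2)$, and for small $\ell>0$ let $\rho(x)=\rho_0(x)(1+\delta\cos(x_1/\ell))$. Here $\rho_0$ has been multiplied by a constant $1+O(\ell)$ so that $\int\rho=1$. In this section implicit constants depend only on $\Omega$ and the original $\rho_0$.

Fix $y\in\Omega$. For $r<\min\{\ell,d(y)\}$ let $\nu_r$ be the uniform law on $B(y,r)$. By \eqref{eq:Gexp},
\begin{equation}\label{eq:Rlim}
\lim_{r\to0}\Big(\nor{\nu_r-\rho}_{-1}^2+\frac{\log r}{2\pi\rho(y)}\Big)=R(y)+O(1).
\end{equation}
Let $\Psi(z)=-\frac12\log(|z|^2+\ell^2)$. We test \eqref{eq:norm} with $\varphi=\varphi_1+\varphi_2$, where
\[
\varphi_1(x)=\frac1{2\pi\rho(y)}\log_+\frac\ell{\max\{|x-y|,r\}},\qquad
\varphi_2(x)=\frac{\Psi\big(x-y-(\delta\ell\sin(x_1/\ell),0)\big)}{2\pi\rho_0(y)} .
\]
First,
\[
\int\varphi\,(\nu_r-\rho)=\frac{\log(\ell/r)}{2\pi\rho(y)}+\frac{\log(1/\ell)}{2\pi\rho_0(y)}+O(1).
\]
Next, $\rho$ and $\varphi_2$ are $O(1/\ell)$-Lipschitz, so
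\[
\int\rho|\nabla\varphi_1|^2\le\frac{\log(\ell/r)}{2\pi\rho(y)}+O(1),\qquad\int\rho\nabla\varphi_1\cdot\nabla\varphi_2=O(1).
\]
In $\int\rho|\nabla\varphi_2|^2$ we may replace $\rho_0(x)$ by $\rho_0(y)$, and the argument of $\nabla\Psi$ by $x-y$, with error $O(1)$. Indeed $|\nabla^i\Psi(z)|\les(|z|+\ell)^{-i}$ for $i=1,2$. We then enlarge $\Omega$ to $B(y,\operatorname{diam}\Omega)$, on which each $(\partial_i\Psi)^2(\cdot-y)$ has integral $\pi\log(1/\ell)+O(1)$. The oscillating factors multiplying $(\partial_1\Psi)^2$ and $(\partial_2\Psi)^2$ are $(1+\delta\cos)(1-\delta\cos)^2$ and $1+\delta\cos$. An integration by parts replaces them by their means $1-\delta^2/2$ and $1$, again with error $O(1)$. Thus
\[
\int\rho|\nabla\varphi_2|^2\le\Big(1-\frac{\delta^2}4\Big)\frac{\log(1/\ell)}{2\pi\rho_0(y)}+O(1).
\]
By \eqref{eq:norm} and \eqref{eq:Rlim},
\[
R(y)\ge\frac{\log(1/\ell)}{2\pi}\Big(\frac{1+\delta^2/4}{\rho_0(y)}-\frac1{\rho(y)}\Big)-C .
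\]
Since $\int_\Omega\rho/\rho_0=|\Omega|+O(\ell)$, we obtain $\int R\rho\ge\frac{\delta^2|\Omega|}{8\pi}\log(1/\ell)-C$. Choosing $\delta$ small and then letting $\ell\to0$ completes the proof.\qed

\end{document}
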